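\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{natbib}
\usepackage{enumerate}
\usepackage{tikz}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}

\title{Lipschitz regression and optimal transport in the plane:\\ almost-linear time through slack sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fitting a Lipschitz function to $n$ points in the Euclidean plane is a convex program with a constraint for every pair of points. With a linear loss, it is the dual of the Euclidean transportation problem, whose optimal value is the earth mover's distance. Known near-linear algorithms for these problems depend polynomially on the inverse accuracy $1/\epsilon$. With logarithmic dependence, the best bounds we know of are essentially $n^2$, or $n^{3/2}$ in the special case of bipartite matching. We give an algorithm for arbitrary separable convex losses that runs in time $n^{1+o(1)}\log^{O(1)}(U/\epsilon)$, where $U$ bounds the size of the input numbers. It returns an exactly Lipschitz solution within $\epsilon$ of the optimum, and it also produces a transportation plan or a perfect matching within $\epsilon$ of the optimum. The main step is a geometric theorem: for any Lipschitz function on a planar point set, the slacks of all the pairwise constraints are encoded, up to a constant factor, by a directed graph of near-linear size that can be built in near-linear time. In every fixed dimension above two, the same framework gives a truly subquadratic algorithm.
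\end{abstract}

\section{Introduction}

Given points $x_1,\ldots,x_n$ in the plane, many problems ask for the best values $t_1,\ldots,t_n$ subject to the Lipschitz constraints $|t_i-t_j|\leq \|x_i-x_j\|$. If ``best'' refers to squared error against observed responses, this is Lipschitz regression, a basic nonparametric method \citep{luxburg2004, gottlieb2017}. If it refers to a linear objective, this is the Kantorovich--Rubinstein dual of moving one distribution of mass onto another at minimum Euclidean cost. The case of unit masses is Euclidean bipartite matching, whose complexity has been a standing question in computational geometry since the work of \citet{vaidya1989}.

The input has size $O(n)$, but the program has about $n^2$ constraints. Fast algorithms have dealt with this in two ways. Approximation algorithms replace the Euclidean distance by a sparse substitute, such as a spanner, that is correct up to a factor $1+\epsilon$. They run in near-linear time, but the size of the substitute is polynomial in $1/\epsilon$, and the advantage disappears when many digits are required. Primal--dual algorithms keep the true distances and search through the constraints with geometric data structures. They reach any accuracy, but they perform a polynomial number of searches, each of roughly linear cost. Whether near-linear time and high accuracy can be had together has remained open. For general masses or general losses, we know of no subquadratic high-accuracy algorithm at all.

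We show that they can be had together, up to a factor $n^{o(1)}$. The quantity we sparsify is the \emph{slack} of each constraint at the current solution. Distances must be approximated very well to be useful, but a constant-factor approximation of the slacks is enough to remove a constant fraction of the remaining error. A logarithmic number of rounds then gives high accuracy. The difficulty is that slacks are not a symmetric metric, they change in every round, and quadratically many of them can be close to zero.

\begin{figure}[t]
\centering
\begin{tikzpicture}[scale=1.05]
\draw[gray] (-3,-0.2) rectangle (-1,1.8);
\draw[gray] (1,-0.6) rectangle (3,1.4);
\draw[dashed] (0,-0.9) -- (0,2.1);
\draw[thick] (-2.6,1.4) -- (2.5,0.1);
\draw[thick, blue] (-1.5,0.7) -- (1.5,0.3);
\draw[dotted, thick] (-2.6,1.4) -- (0,0.5) -- (2.5,0.1);
\fill (-2.6,1.4) circle (1.6pt) node[below] {$p$};
\fill (2.5,0.1) circle (1.6pt) node[below] {$q$};
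\fill[blue] (-1.5,0.7) circle (1.6pt) node[below] {$p^*$};
\fill[blue] (1.5,0.3) circle (1.6pt) node[above right] {$q^*$};
\fill[blue] (0,0.5) circle (2pt);
\node[blue] at (0.25,0.2) {$s_0$};
\node at (0.28,0.98) {$s^*$};
\end{tikzpicture}
\caption{The segment $pq$ crosses a separating line at $s^*$. Among the points on the left, $p^*$ gives the strongest lower bound on a Lipschitz extension at $s^*$. Among those on the right, $q^*$ gives the strongest upper bound. Rerouting $pq$ through the crossing point $s_0$ of $p^*q^*$ (dotted) multiplies its slack by at most a constant. Only linearly many pairs $(p^*,q^*)$ occur.}
\label{fig:portal}
\end{figure}

Figure~\ref{fig:portal} shows how we get around this. A line separating two groups of points carries two functions, the smallest and the largest value that a Lipschitz extension could take given the group on one side. By the triangle inequality, all constraints between the groups hold exactly when the first function lies below the second. These two envelopes have linear complexity, and we show that they also determine a linear-size set of points on the line through which every slack can be routed. A unimodality property of Euclidean distance then reduces the routing to orthogonal range searching.

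Our guarantees are of the usual weakly polynomial kind: the running time is polynomial in the number of input bits per coordinate and in the number of correct output bits. We do not solve the problem exactly over the real numbers, a distinction we return to in Section~\ref{sec:discussion}.

\subsection{Related work}

We suppress polylogarithmic factors in this discussion. For planar Euclidean matching, \citet{vaidya1989} obtained time $n^{5/2}$. Better dynamic nearest neighbor structures reduced this to essentially $n^2$ \citep{agarwal1999, kaplan2020}. For planar transportation, \citet{atkinson1995} obtained $n^{5/2}$ and \citet{agarwal2017} obtained $n^2$. These algorithms are exact in the real RAM. Applying the minimum-cost flow algorithm of \citet{chen2022} to all pairs gives $n^{2+o(1)}$ at high accuracy, including for convex losses.

The closest results to ours are those of \citet{sharathkumar2012} and \citet{sharathkumar2013}. The former uses cost scaling \citep{gabow1989} to find a matching within $\epsilon$ of the optimum in time $n^{3/2}$, with logarithmic dependence on $\epsilon$. Its extension to transportation depends polynomially on the total mass. The latter finds an exact matching for bounded integer coordinates in time essentially $n^{3/2}$, using the observation that nearly tight edges form an essentially planar graph once the accuracy is high enough. We need to control nearly tight edges at every accuracy, including the range in which they cross freely. Subquadratic exact matching is also known for random inputs \citep{gattani2023}.

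A second line of work achieves near-linear time with polynomial dependence on $1/\epsilon$. See \citet{khesin2019} and \citet{fox2020} for transportation, and \citet{gottlieb2017} for spanner-based Lipschitz regression. In dimension slowly growing with $n$, computing the earth mover's distance exactly requires essentially quadratic time under the orthogonal vectors conjecture \citep{rohatgi2019}.

Several of our ingredients are standard. Boosting a crude approximation by reweighting with potentials goes back to scaling algorithms and to \citet{klein1997}, and our treatment of convex losses is in the spirit of \citet{hochbaum1990} and \citet{adil2019}. Compressing a dense graph by auxiliary vertices is due to \citet{feder1995}, and \citet{cabello2024} combine such compression with almost-linear flow algorithms for geometric maximum and bottleneck matching. Portals on separating lines are familiar from \citet{arora1998}, where their number grows with the accuracy and their positions do not depend on a dual solution. The envelopes are those of \citet{mcshane1934} and \citet{whitney1934}. The new ingredient is Theorem~\ref{thm:plane}, together with the observation that it suffices for high accuracy.

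\section{Model and notation}
\label{sec:model}

The dimension $d$ is a constant and $\|\cdot\|$ is the Euclidean norm. We study the program
\begin{equation}
\begin{aligned}
\text{minimize}\quad & G(t)=\sum_{i=1}^n g_i(t_i)\\
\text{subject to}\quad & t_i-t_j\leq \|x_i-x_j\|\ \text{ for all } i,j,\qquad t\in[-R,R]^n,
\end{aligned}
\label{eq:program}
\end{equation}
and write $G^*$ for its optimal value. A vector satisfying the pairwise constraints is called \emph{Lipschitz}. The \emph{slack} of the ordered pair $(i,j)$ at $t$ is
\begin{equation}
c_t(i,j)=\|x_i-x_j\|-t_i+t_j,
\end{equation}
so $t$ is Lipschitz exactly when all its slacks are nonnegative.

\begin{assumption}
\label{ass:points}
The $x_i$ are distinct points of $\{0,\ldots,U\}^d$, where $U\geq n\geq 2$, and $R$ is an integer in $[1,U]$.
\end{assumption}

\begin{assumption}
\label{ass:loss}
Each $g_i$ is convex and $U$-Lipschitz on $[-R,R]$. Its value at a rational number with $b$ bits is rational and can be computed in time polynomial in $b$ and $\log U$.
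\end{assumption}

Fixed-point inputs and other Lipschitz constants reduce to this case by rescaling. Coincident points can be merged by adding their losses.

In the \emph{transportation problem}, we are given integers $\mu_i$ with $|\mu_i|\leq U$ and $\sum_i\mu_i=0$. A \emph{plan} sends amounts $\gamma_{ij}\geq0$ from points with $\mu_i>0$ to points with $\mu_j<0$, so that $\mu_i$ units leave $i$ and $|\mu_j|$ units reach $j$. Its cost is $\sum_{ij}\gamma_{ij}\|x_i-x_j\|$. By Kantorovich--Rubinstein duality, the minimum cost is
\begin{equation}
W=\max\Big\{\sum_i\mu_it_i : t\text{ is Lipschitz}\Big\},
\label{eq:kr}
\end{equation}
which is \eqref{eq:program} with linear losses.

We use one algorithm as a black box. Consider a directed graph with $m$ arcs, with integer lengths $\ell_a$, capacities $u_a$ that are nonnegative integers or $\infty$, and integer node weights $b_v$ that sum to zero. Let $C\geq2$ bound the absolute values of the finite numbers. The problem
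\begin{equation}
\min_{\pi}\ \sum_v b_v\pi_v+\sum_{a=(v,w)}u_a\max\{0,\pi_v-\pi_w-\ell_a\},
\label{eq:potential}
\end{equation}
in which $u_a=\infty$ denotes the hard constraint $\pi_v-\pi_w\leq\ell_a$, is the linear programming dual of minimum-cost flow \citep{ahuja1993}. When its optimum is finite, an integral optimal flow can be found with high probability in time $m^{1+o(1)}\log^{O(1)}C$ \citep{chen2022}. An integral optimal $\pi$ is then obtained within the same bound from one shortest path computation in the residual graph \citep{bernstein2022}. Optimality of the pair is easy to check, so we may repeat until we succeed. Accordingly, our outputs are always correct and our running times are expectations.

Running times count bit operations. All of our geometric decisions compare algebraic numbers of constant degree, which can be done exactly in time polynomial in the bit length of their defining data.

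\section{Slack sparsification}
\label{sec:framework}

We first reduce \eqref{eq:program} to a combinatorial task that involves no losses, and then solve that task in two settings. A step $h$ keeps $t+h$ Lipschitz exactly when $h_i-h_j\leq c_t(i,j)$ for all $i,j$. To approximate this system, it is enough to know roughly which slacks lie below each threshold.

\begin{definition}
\label{def:connector}
Let $t$ be Lipschitz, $\delta>0$ and $\kappa\geq1$. A \emph{$(\delta,\kappa)$-connector} for $t$ is an acyclic directed graph with sources $1^+,\ldots,n^+$, sinks $1^-,\ldots,n^-$, and any number of internal nodes, in which every path has at most four arcs, such that:
\begin{enumerate}[(i)]
\item if $i\neq j$ and $c_t(i,j)\leq\delta$, then there is a path from $i^+$ to $j^-$;
\item if there is a path from $i^+$ to $j^-$, then $c_t(i,j)\leq\kappa\delta$.
\end{enumerate}
\end{definition}

\begin{assumption}
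\label{ass:connector}
There are a constant $\kappa$ and a bound $M\geq n$ with the following property. For every Lipschitz $t$ and every $\delta>0$ whose entries are rationals with $b$ bits, a $(\delta,\kappa)$-connector with $M\log^{O(1)}U$ nodes and arcs can be built in time $M(b+\log U)^{O(1)}$.
\end{assumption}

Our first result, proved in Appendix~\ref{sec:proofs}, says that optimization is then essentially no harder than building connectors.

\begin{theorem}
\label{thm:framework}
Suppose Assumptions~\ref{ass:points} and \ref{ass:connector} hold, and let $0<\epsilon<1/2$. In expected time $M^{1+o(1)}\log^{O(1)}(U/\epsilon)$, we can compute:
\begin{enumerate}[(a)]
\item under Assumption~\ref{ass:loss}, a feasible point $\hat t$ of \eqref{eq:program} with $G(\hat t)\leq G^*+\epsilon$;
\item an integral transportation plan of cost at most $W+\epsilon$, given as a list of its nonzero entries.
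\end{enumerate}
\end{theorem}

In each round, the algorithm builds connectors at geometrically spaced thresholds $\delta$, and imposes $h_i-h_j\leq\delta/2$ on every pair joined at threshold $\delta$. Property (i) makes every such step feasible. Property (ii) makes it possible to move a fraction $1/(2\kappa)$ of the way to an optimal solution. The best step is found by one instance of \eqref{eq:potential} on the union of the connectors. By convexity, it removes at least that fraction of the error, up to rounding.

\subsection{Connectors in fixed dimension}

For fixed $i$, the condition $c_t(i,j)\leq\delta$ asks whether $(x_j,t_j)$ lies in a cone. Standard range searching therefore gives a first bound.

\begin{theorem}
\label{thm:general}
For every fixed $d$ and $\zeta>0$, Assumption~\ref{ass:connector} holds with $\kappa=1$ and $M=n^{2-1/(d+2)+\zeta}$.
\end{theorem}

This construction uses neither the freedom to take $\kappa>1$ nor the fact that $t$ is Lipschitz. We use both next.

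\subsection{Connectors in the plane}

Our main structural result removes the polynomial overhead when $d=2$.

\begin{theorem}
\label{thm:plane}
Let $d=2$. For every Lipschitz $t$ and every $\delta>0$, there is a $(\delta,3605)$-connector with $O(n\log^2n\log U)$ nodes and arcs. It can be built deterministically in time $n(b+\log U)^{O(1)}$, where $b$ is the bit length of $\delta$ and of the entries of $t$. Thus Assumption~\ref{ass:connector} holds with $M=n$.
\end{theorem}

We describe the construction here and prove the theorem in Appendix~\ref{sec:proofs}. A quadtree reduces the problem to pairs $(p,q)$ with $p\in A$ and $q\in B$, where $A$ and $B$ lie in well-separated squares on opposite sides of a line. Let $z_s$ be the point at position $s$ on this line, and define
\begin{equation}
\alpha_p(s)=t_p-\|p-z_s\|,\qquad \beta_q(s)=t_q+\|q-z_s\|,\qquad
\alpha=\max_{p\in A}\alpha_p,\qquad \beta=\min_{q\in B}\beta_q.
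\label{eq:envelopes}
\end{equation}
Since the segment $pq$ crosses the line, the triangle inequality gives
\begin{equation}
c_t(p,q)=\min_s\big\{\beta_q(s)-\alpha_p(s)\big\}
=\min_s\big\{(\beta_q-\beta)(s)+(\beta-\alpha)(s)+(\alpha-\alpha_p)(s)\big\}.
\label{eq:split}
\end{equation}
All three terms are nonnegative, the middle one because $t$ is Lipschitz. So a slack is small exactly when all three are small at a common point, and none of them involves both $p$ and $q$.

Two issues remain. First, the minimum in \eqref{eq:split} is over a continuum. A uniform grid fine enough for slack $\delta$ would have size polynomial in $1/\delta$. We show instead that $O(|A|+|B|)$ \emph{portals}, read off from the two envelopes, approximate every minimum within a constant factor. The reason is that the functions $\beta_q-\alpha_p$ all have comparable curvature and none of them dips below zero.

Second, we must join $p$ to the portals at which $\alpha_p$ is close to $\alpha$. These portals can form many separate intervals, and there can be quadratically many such incidences in total. We order $A$ from farthest to nearest to the line. The set on which $\alpha_p$ is close to the envelope of the points \emph{up to $p$} turns out to be a single interval. Whether that partial envelope is close to the full one is a threshold condition on the rank of $p$. Together these two conditions form an orthogonal range query.

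\section{Running times}
\label{sec:times}

We now combine the preceding results. Their constants are large, and we have not tried to optimize them.

\subsection{Lipschitz regression}

\begin{theorem}
\label{thm:regression}
Under Assumptions~\ref{ass:points} and \ref{ass:loss}, a feasible point of \eqref{eq:program} within $\epsilon$ of the optimal value can be computed in expected time
\begin{equation}
\begin{cases}
n^{1+o(1)}\log^{O(1)}(U/\epsilon) & \text{if } d=2,\\[2pt]
n^{2-1/(d+2)+\zeta}\log^{O(1)}(U/\epsilon) & \text{if } d\geq3,\text{ for any fixed }\zeta>0.
\end{cases}
\label{eq:times}
\end{equation}
In particular, given integer responses $|y_i|\leq U$, let $t^*$ minimize $\sum_i(t_i-y_i)^2$ over all Lipschitz vectors. Then a Lipschitz $\hat t$ with $\|\hat t-t^*\|\leq\epsilon$ can be computed in the same time.
\end{theorem}

The theorem covers absolute, quantile, Huber and hinge losses as well. Because $\hat t$ is exactly Lipschitz, the formula $x\mapsto\max_i\{\hat t_i-\|x-x_i\|\}$ extends it to the whole space without increasing the Lipschitz constant.

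\subsection{Transportation and matching}

\begin{theorem}
\label{thm:transport}
Under Assumption~\ref{ass:points}, an integral transportation plan of cost at most $W+\epsilon$ and a Lipschitz vector $\hat t$ with $\sum_i\mu_i\hat t_i\geq W-\epsilon$ can be computed in the expected time \eqref{eq:times}. If every $\mu_i$ is $\pm1$, the plan is a perfect matching.
\end{theorem}

Thus, in the plane, polynomially bounded instances can be solved to inverse polynomial accuracy in time $n^{1+o(1)}$, with a certificate of that accuracy. The exponent of $n$ is optimal, since the output has at least $n$ entries.

\section{Discussion}
\label{sec:discussion}

We have shown that the quadratic number of Euclidean Lipschitz constraints in the plane is not an obstacle to high-accuracy optimization. The only superpolylogarithmic overhead in our planar bound comes from minimum-cost flow, so a near-linear flow algorithm would give a near-linear algorithm here.

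Our results leave the exact real RAM problem open. The costs of two matchings are sums of square roots, and the known bounds on how close two different sums can be are far too weak for our precision to separate them. Our matching is exactly optimal whenever every suboptimal matching costs more than $W+\epsilon$, but we do not claim exactness in general.

We also do not know the right exponent in higher dimensions. The planar proof depends on the separating set being a line, which gives envelopes of linear complexity and makes their superlevel sets intervals. By Theorem~\ref{thm:framework}, any smaller connectors for $d\geq3$ would translate directly into faster algorithms.

\appendix

\section{Proofs of results}
\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:framework}}

Throughout this subsection, let $\theta=1/(2\kappa)\leq1/2$, and let $\eta$ be the largest power of two with
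\begin{equation}
\eta\leq\frac{\theta\epsilon}{12nU^2}.
\label{eq:eta}
\end{equation}
Put $\delta_k=2^k\eta$ for $1\leq k\leq K$, where $K=O(\log(U/\epsilon))$ is the least integer with $\delta_K\geq(d+2)U$.

Given a feasible $t$, we first shrink it to $t'=(1-\eta)t$. For $i\neq j$,
\begin{equation}
c_{t'}(i,j)=(1-\eta)c_t(i,j)+\eta\|x_i-x_j\|\geq\eta.
\end{equation}
We also have $c_{t'}(i,j)\leq(d+2)U$, $|t'_i|\leq R-\eta$, and $G(t')\leq G(t)+nU^2\eta$. Let $H_k$ be a $(\delta_k,\kappa)$-connector for $t'$. Write $i\to_kj$ if $H_k$ has a path from $i^+$ to $j^-$. For $i\neq j$, choosing the least $k\geq 1$ with $c_{t'}(i,j)\leq\delta_k$ and applying Definition~\ref{def:connector}(i) shows that
\begin{equation}
\text{there is a $k$ with } i\to_kj \text{ and } \delta_k/2\leq c_{t'}(i,j).
\label{eq:some_level}
\end{equation}
Call $h\in\R^n$ \emph{admissible} if $h_i-h_j\leq\delta_k/2$ whenever $i\to_kj$.

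\begin{lemma}
\label{lem:admissible}
If $h$ is admissible, then $t'+h$ is Lipschitz. If $t^*$ is Lipschitz, then $\theta(t^*-t')$ is admissible.
\end{lemma}

\begin{proof}
By \eqref{eq:some_level}, an admissible $h$ satisfies $h_i-h_j\leq c_{t'}(i,j)$ for all $i\neq j$, which is the first claim. For the second, let $h^*=t^*-t'$ and suppose $i\to_kj$. Since $t^*$ is Lipschitz, Definition~\ref{def:connector}(ii) gives $h^*_i-h^*_j\leq c_{t'}(i,j)\leq\kappa\delta_k$. Multiply by $\theta$.
\end{proof}

Next we approximate the losses. Let $\Delta_i(h)=g_i(t'_i+h)-g_i(t'_i)$, which is defined on $[-R-t'_i,R-t'_i]$. Its \emph{knots} are $0$ and the numbers $\pm2^k\eta$, $k\geq0$, that lie in this interval. They include $\pm\eta$, and there are $O(K)$ of them. Let $D_i$ be their convex hull, and let $\bar\Delta_i:D_i\to\R$ interpolate $\Delta_i$ linearly between consecutive knots. Then $\bar\Delta_i$ is convex and $U$-Lipschitz, $\bar\Delta_i(0)=0$, and $\Delta_i\leq\bar\Delta_i$ on $D_i$.

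\begin{lemma}
\label{lem:surrogate}
For every $h\in[-R-t'_i,R-t'_i]$, we have $\theta h\in D_i$ and $\bar\Delta_i(\theta h)\leq\theta\Delta_i(h)+U\eta$.
\end{lemma}

\begin{proof}
If $|h|<\eta$, then $\theta h\in D_i$, and both $|\bar\Delta_i(\theta h)|$ and $|\theta\Delta_i(h)|$ are at most $U\eta/2$. Otherwise there is a knot $b$ with the sign of $h$ and $|h|/2<|b|\leq|h|$. Then $\theta h$ lies between $0$ and $b$. Convexity of $\bar\Delta_i$ and of $\Delta_i$, both of which vanish at $0$, gives
\[
\bar\Delta_i(\theta h)\leq\frac{\theta h}{b}\,\Delta_i(b)\leq\frac{\theta h}{b}\cdot\frac bh\,\Delta_i(h)=\theta\Delta_i(h).\qedhere
\]
\end{proof}

Finally, round each slope of $\bar\Delta_i$ down to a multiple of $\eta$, keeping the value $0$ at $0$. The resulting function $\hat\Delta_i$ is convex, and $|\hat\Delta_i-\bar\Delta_i|\leq2U\eta$ on $D_i$.

\begin{lemma}
\label{lem:flow}
Given the connectors, a minimizer of $\sum_i\hat\Delta_i(h_i)$ over admissible $h\in\prod_iD_i$, with all entries multiples of $\eta$, can be found in expected time $M^{1+o(1)}\log^{O(1)}(U/\epsilon)$.
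\end{lemma}

\begin{proof}
Delete the internal nodes that reach no sink. Take the union of the $H_k$, keeping their internal nodes distinct and identifying all copies of $i^+$ and $i^-$ with a single node $i$. Give these arcs infinite capacity. An arc of $H_k$ has length $\delta_k/(2\eta)$ if it leaves a source, and length $0$ otherwise. Add a root $o$, and let $h_i=\eta(\pi_i-\pi_o)$.

The constraints on these arcs can be met by some choice of internal potentials if and only if $h$ is admissible. Indeed, summing the constraints along a path of $H_k$ gives $h_i-h_j\leq\delta_k/2$. Conversely, if $h$ is admissible, assign to each internal node the minimum of $\pi_j$ over the sinks $j^-$ that it reaches in its own connector.

The constraint $h_i\in D_i$ is expressed by two arcs of infinite capacity between $i$ and $o$. On $D_i$, the function $\hat\Delta_i$ is an affine function plus a sum of terms $\sigma\max\{0,h_i-b\}$, where $b$ is a knot and $\sigma\geq0$ is the increase in slope at $b$. Each such term becomes an arc from $i$ to $o$ with length $b/\eta$ and capacity $\sigma/\eta$. The linear parts become node weights, with the weight of $o$ chosen to make their sum zero.

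Up to an additive constant and the factor $\eta^2$, we have now written the problem in the form \eqref{eq:potential}. There are $M\log^{O(1)}(U/\epsilon)$ arcs, and the data are integers bounded by $(U/\epsilon)^{O(1)}$. The optimum is finite because $h=0$ is allowed and the $D_i$ are bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}(a)]
Start from $t=0$. In each round, form $t'$, build the connectors, compute $h$ by Lemma~\ref{lem:flow}, and replace $t$ by $t'+h$. The new point is Lipschitz by Lemma~\ref{lem:admissible}, and it lies in $[-R,R]^n$ because $h_i\in D_i$.

Let $t^*$ be optimal and $h^*=t^*-t'$. By Lemmas~\ref{lem:admissible} and \ref{lem:surrogate}, $\theta h^*$ is a competitor in the problem solved by $h$. Therefore
\begin{align*}
G(t'+h)-G(t')&\leq\sum_i\bar\Delta_i(h_i)\leq\sum_i\hat\Delta_i(h_i)+2nU\eta\leq\sum_i\hat\Delta_i(\theta h_i^*)+2nU\eta\\
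&\leq\sum_i\bar\Delta_i(\theta h_i^*)+4nU\eta\leq\theta\big(G^*-G(t')\big)+5nU\eta.
\end{align*}
Accounting for the shrinking step, we obtain
\begin{equation}
G(t'+h)-G^*\leq(1-\theta)\big(G(t)-G^*\big)+6nU^2\eta.
\end{equation}
The initial error is at most $nU^2$. By \eqref{eq:eta}, after $T=\lceil\theta^{-1}\ln(2nU^2/\epsilon)\rceil$ rounds the error is at most $\epsilon/2+6nU^2\eta/\theta\leq\epsilon$.

Each round adds $O(\log(1/\eta))$ bits to the entries of $t$, so they always have $O(\log^2(U/\epsilon))$ bits. We build $TK$ connectors and solve $T$ flow problems, which gives the stated running time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:framework}(b)]
The objective in \eqref{eq:kr} is unchanged by adding a constant to $t$, so it has a maximizer with entries bounded by $dU$. Replace $U$ by $dU$, and take $R=U$ and $g_i(s)=-\mu_is$. Run part (a) with accuracy $\theta\epsilon/2$, and shrink the output once more, using the value of $\eta$ from that run. We obtain a Lipschitz $t'$ with
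\begin{equation}
\Gamma:=W-\sum_i\mu_it'_i\leq\theta\epsilon,
\end{equation}
whose connectors $H_k$ satisfy \eqref{eq:some_level}. Every plan $\gamma$ satisfies
\begin{equation}
\sum_{ij}\gamma_{ij}\|x_i-x_j\|=\sum_i\mu_it'_i+\sum_{ij}\gamma_{ij}c_{t'}(i,j).
\label{eq:reduced}
\end{equation}
In particular, an optimal plan has $\sum_{ij}\gamma_{ij}c_{t'}(i,j)=\Gamma$.

Take the union of the $H_k$, identifying the copies of each source and, separately, the copies of each sink. Put supply $\mu_i$ at $i^+$ if $\mu_i>0$, and demand $|\mu_j|$ at $j^-$ if $\mu_j<0$. Arcs are uncapacitated. An arc of $H_k$ costs $\delta_k/2$ if it leaves a source, and $0$ otherwise. These costs are integer multiples of $\eta$. By \eqref{eq:some_level}, an optimal plan can be routed in this network at cost at most $\Gamma$.

Compute an integral minimum-cost flow and decompose it into paths. This takes a linear number of arithmetic operations, since each path has at most four arcs and its removal empties an arc. The endpoints of the paths define an integral plan $\hat\gamma$. Each path lies in a single $H_k$, where it costs $\delta_k/2$ and joins a pair with slack at most $\kappa\delta_k$. Hence
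\[
\sum_{ij}\hat\gamma_{ij}c_{t'}(i,j)\leq2\kappa\Gamma\leq\epsilon.
\]
By \eqref{eq:reduced} and \eqref{eq:kr}, the cost of $\hat\gamma$ is at most $W+\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

We use the partition trees of \citet{matousek1992}. For fixed $D$ and $\zeta>0$, any $n$ points of $\R^D$ can be preprocessed in $O(n\log n)$ operations into a family of canonical subsets of total size $O(n\log n)$. The points in an intersection of two halfspaces can then be written as a union of $O(n^{1-1/D+\zeta})$ canonical subsets, which are found within the same bound.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $r_i=\delta+t_i$. The condition $c_t(i,j)\leq\delta$ reads $\|x_i-x_j\|\leq r_i-t_j$, which is equivalent to
\[
t_j\leq r_i\qquad\text{and}\qquad\big(\|x_j\|^2-t_j^2\big)-2\langle x_i,x_j\rangle+2r_it_j\leq r_i^2-\|x_i\|^2.
\]
For fixed $i$, these are two linear inequalities in the point $(x_j,t_j,\|x_j\|^2-t_j^2)\in\R^{d+2}$. Build a partition tree on these points. Create an internal node for each canonical subset, with an arc to $j^-$ for each of its members $j$. Join $i^+$ to the canonical subsets that answer its query. The result is a $(\delta,1)$-connector of the stated size.
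\end{proof}

\subsection{Proof of Theorem~\ref{thm:plane}}

In this subsection we identify each index with its point. The first step is a standard well-separated pair decomposition \citep{callahan1995}, in a form that fixes the constants.

\subsubsection{Separated pairs of cells}

For $r=1/2,1,2,\ldots$, up to the first power of two exceeding $U$, tile the plane by the cells $[ar,(a+1)r)\times[a'r,(a'+1)r)$ with integer indices $(a,a')$. Call an ordered pair of cells of the same size \emph{separated} if their indices are at $\ell_\infty$ distance $2$ or $3$.

\begin{lemma}
\label{lem:cells}
Every ordered pair of distinct input points lies in some separated pair of cells. Every input point lies in $O(\log U)$ separated pairs.
\end{lemma}

\begin{proof}
For two distinct points, the distance between the indices of their cells is at least $2$ when $r=1/2$, and it is $0$ at the largest $r$. Consider the last $r$ at which it is at least $2$. It cannot be $4$ or more, because it would then still be at least $2$ at side length $2r$. For the second claim, each cell is separated from $40$ others, and there are $O(\log U)$ sizes.
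\end{proof}

Fix a separated pair of side $r$, containing nonempty sets of input points $A$ and $B$. Let $N=|A|+|B|$. After exchanging the axes, reflecting and translating as needed, the vertical axis lies midway between the two cells. We can then write
\[
p=(-u_p,v_p)\ \text{ for } p\in A,\qquad q=(u_q,v_q)\ \text{ for } q\in B,
\]
where every $u$ lies in $[r/2,2r]$ and every $v$ lies in a common interval $I$ of length $4r$. We call $u_p$ the \emph{depth} of $p$. Define $\alpha_p$, $\beta_q$, $\alpha$ and $\beta$ by \eqref{eq:envelopes}, with $z_s=(0,s)$.

For every $p$ and $q$, the function $\beta_q-\alpha_p$ attains its minimum $c_t(p,q)\geq0$ where the segment $pq$ crosses the axis, which is a point of $I$. Hence
\begin{equation}
\alpha_p\leq\alpha\leq\beta\leq\beta_q.
\label{eq:sandwich}
\end{equation}
The statements below about $A$ and the $\alpha_p$ apply equally to $B$ and the $-\beta_q$, which have the same form with $t_q$ replaced by $-t_q$.

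\subsubsection{Envelopes and portals}

\begin{lemma}
\label{lem:unimodal}
Let $p,p'\in A$ be distinct, with $u_p\leq u_{p'}$. The derivative of $\alpha_p-\alpha_{p'}$ has the sign of a nonincreasing affine function that is not identically zero. Consequently, every superlevel set of $\alpha_p-\alpha_{p'}$ is an interval, possibly empty or unbounded, and $\alpha_p-\alpha_{p'}$ has at most two zeros.
\end{lemma}

\begin{proof}
We have $\alpha_p'(s)=-\psi((s-v_p)/u_p)$, where $\psi(w)=w/\sqrt{1+w^2}$ is strictly increasing. So the derivative of the difference has the sign of
\[
\frac{s-v_{p'}}{u_{p'}}-\frac{s-v_p}{u_p}.
\]
This is affine in $s$, with slope $1/u_{p'}-1/u_p\leq0$, and it vanishes identically only if $p=p'$. The difference is therefore strictly monotone, or strictly increasing and then strictly decreasing.
\end{proof}

The upper envelope of $k$ continuous functions, any two of which meet at most twice, has at most $2k-1$ pieces and can be computed in $O(k\log k)$ operations \citep{sharir1995}. We may therefore cover $I$ by $O(N)$ closed intervals, on each of which $\alpha=\alpha_{p^*}$ and $\beta=\beta_{q^*}$ for a single pair $(p^*,q^*)$. For each such pair, the position at which the segment $p^*q^*$ crosses the axis is a \emph{portal}. It need not lie in the interval that produced it. The set $S\subset I$ of portals consists of $O(N)$ rational numbers.

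\begin{lemma}
\label{lem:portal}
For all $p\in A$ and $q\in B$, there is a portal $s_0\in S$ with
\begin{equation}
\beta_q(s_0)-\alpha_p(s_0)\leq721\,c_t(p,q).
\end{equation}
\end{lemma}

\begin{proof}
The second derivative of $s\mapsto\sqrt{u^2+(s-v)^2}$ is $u^2/(u^2+(s-v)^2)^{3/2}$. When $u\in[r/2,2r]$ and $s,v\in I$, this is at most $1/u\leq2/r$, and at least $(r^2/4)/(20r^2)^{3/2}\geq1/(360r)$. Thus, for every pair of points in $A\times B$, the corresponding difference satisfies
\begin{equation}
\frac1{180r}\leq(\beta_q-\alpha_p)''\leq\frac4r\qquad\text{on } I.
\label{eq:curvature}
\end{equation}

Let $s^*\in I$ minimize $\beta_q-\alpha_p$. Let $(p^*,q^*)$ be the pair attached to an interval containing $s^*$, and let $s_0$ be its portal. The function $\phi=\beta_{q^*}-\alpha_{p^*}$ is minimized at $s_0$, where it is nonnegative. By \eqref{eq:sandwich},
\[
\phi(s^*)=\beta(s^*)-\alpha(s^*)\leq\beta_q(s^*)-\alpha_p(s^*)=c_t(p,q).
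\]
The lower bound in \eqref{eq:curvature}, applied to $\phi$, now gives
\[
\frac{(s^*-s_0)^2}{360r}\leq\phi(s^*)-\phi(s_0)\leq c_t(p,q).
\]
The upper bound in \eqref{eq:curvature}, applied to $\beta_q-\alpha_p$ at its minimizer, gives
\[
\beta_q(s_0)-\alpha_p(s_0)\leq c_t(p,q)+\frac2r(s_0-s^*)^2\leq721\,c_t(p,q).\qedhere
\]
\end{proof}

\subsubsection{Joining points to portals}

\begin{lemma}
\label{lem:range}
Given $\tau>0$, we can build in $N\log^{O(1)}N$ operations a graph with $O(N\log^2N)$ nodes and arcs, each of whose arcs goes from $A$ to an internal node or from an internal node to $S$, such that for $p\in A$ and $s\in S$:
\begin{enumerate}[(i)]
\item if $\alpha(s)-\alpha_p(s)\leq\tau$, then there is a path from $p$ to $s$;
\item if there is a path from $p$ to $s$, then $\alpha(s)-\alpha_p(s)\leq2\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
List $A$ as $p_1,p_2,\ldots$ in order of nonincreasing depth, and let $E_i=\max_{j\leq i}\alpha_{p_j}$. Define
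\begin{equation}
J_i=\{s\in\R:\alpha_{p_i}(s)\geq E_i(s)-\tau\},\qquad
\iota(s)=\min\{i:E_i(s)\geq\alpha(s)-\tau\}.
\end{equation}
The set $J_i$ is the intersection over $j<i$ of the sets $\{\alpha_{p_i}-\alpha_{p_j}\geq-\tau\}$. By Lemma~\ref{lem:unimodal}, it is an interval. We will join $p_i$ to $s$ exactly when
\begin{equation}
s\in J_i\quad\text{and}\quad\iota(s)\leq i.
\label{eq:query}
\end{equation}
If $\alpha_{p_i}(s)\geq\alpha(s)-\tau$, then both conditions hold, because $\alpha_{p_i}\leq E_i\leq\alpha$. Conversely, \eqref{eq:query} implies
\[
\alpha_{p_i}(s)\geq E_i(s)-\tau\geq E_{\iota(s)}(s)-\tau\geq\alpha(s)-2\tau.
\]
This proves (i) and (ii).

To compute these quantities, store the envelope of the $\alpha_{p_j}$ for each dyadic block of indices $j$. This takes $O(N\log^2N)$ operations. Every prefix is a union of $O(\log N)$ blocks, so $E_i(s)$ and an index attaining it can be found in $O(\log^2N)$ operations. As $E_i(s)$ is nondecreasing in $i$, binary search gives $\iota(s)$ for each portal.

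To find $J_i\cap S$, we search the sorted list of portals. If a probe $s$ lies outside $J_i$, we obtain an index $j<i$ with $(\alpha_{p_i}-\alpha_{p_j})(s)<-\tau$. By Lemma~\ref{lem:unimodal}, $J_i$ lies to the right of $s$ if the derivative of this difference at $s$ is positive, and to the left if it is negative. If the derivative is zero, then $s$ maximizes the difference and $J_i$ is empty. So $O(\log N)$ probes either find a portal in $J_i$ or show that there is none. Two further binary searches find the first and last such portals.

Finally, \eqref{eq:query} is an orthogonal range query on the planar points $(s,\iota(s))$, $s\in S$. A two-dimensional range tree \citep{deberg2008} has canonical subsets of total size $O(N\log^2N)$, and it writes the answer to each query as a union of $O(\log^2N)$ of them. Create an internal node for each canonical subset, with arcs to its members. Join $p_i$ to the nodes that answer its query.
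\end{proof}

We can now assemble the connector.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
Let $\tau=721\delta$. For each separated pair of nonempty cells, apply Lemma~\ref{lem:range} to $A$. Apply it also to $B$ and the functions $-\beta_q$, and reverse the arcs of this second graph. Join the two graphs at the portals, and delete the portals with $\beta(s)-\alpha(s)>\tau$. Identify $p\in A$ with $p^+$ and $q\in B$ with $q^-$. The connector is the union of these graphs over all pairs of cells, with portals and internal nodes kept distinct. It is acyclic, and its paths have at most four arcs.

Suppose $p\neq q$ and $c_t(p,q)\leq\delta$. By Lemma~\ref{lem:cells}, some separated pair has $p\in A$ and $q\in B$. By Lemma~\ref{lem:portal}, one of its portals satisfies $\beta_q(s)-\alpha_p(s)\leq\tau$. By \eqref{eq:sandwich}, each of $(\alpha-\alpha_p)(s)$, $(\beta-\alpha)(s)$ and $(\beta_q-\beta)(s)$ is then at most $\tau$. So this portal is retained, and it lies on a path from $p^+$ to $q^-$.

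Conversely, any path from $p^+$ to $q^-$ passes through a retained portal $s$ of a single pair of cells. By \eqref{eq:split} and Lemma~\ref{lem:range}(ii),
\[
c_t(p,q)\leq2\tau+\tau+2\tau=3605\,\delta.
\]

By Lemma~\ref{lem:cells}, the values of $N$ sum to $O(n\log U)$ over all pairs of cells. This gives the bounds on the size and on the number of operations. The portals are rational with $O(\log U)$ bits, and the breakpoints of the envelopes are roots of quadratic equations in the input data. Each operation therefore takes time $(b+\log U)^{O(1)}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:regression} and \ref{thm:transport}}

\begin{proof}
The running times follow from Theorem~\ref{thm:framework}, using Theorem~\ref{thm:plane} when $d=2$ and Theorem~\ref{thm:general}, with a smaller $\zeta$, when $d\geq3$. The vector $\hat t$ in Theorem~\ref{thm:transport} is the vector $t'$ from the proof of Theorem~\ref{thm:framework}(b). An integral plan with unit masses is a perfect matching.

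For least squares, clipping a Lipschitz vector to $[-U,U]$ keeps it Lipschitz and does not increase the loss, so $t^*$ lies in this box. Take $R=U$, and then replace $U$ by $4U$ so that Assumption~\ref{ass:loss} holds. First-order optimality of $t^*$ gives $G(t)-G(t^*)\geq\|t-t^*\|^2$ for every feasible $t$. It thus suffices to run the algorithm with accuracy $\epsilon^2$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem[Adil et~al.(2019)]{adil2019}
D.~Adil, R.~Kyng, R.~Peng, and S.~Sachdeva. Iterative refinement for $\ell_p$-norm regression. In \emph{SODA}, 2019.

\bibitem[Agarwal et~al.(1999)]{agarwal1999}
P.~K. Agarwal, A.~Efrat, and M.~Sharir. Vertical decomposition of shallow levels in 3-dimensional arrangements and its applications. \emph{SIAM Journal on Computing}, 29, 1999.

\bibitem[Agarwal et~al.(2017)]{agarwal2017}
P.~K. Agarwal, K.~Fox, D.~Panigrahi, K.~R. Varadarajan, and A.~Xiao. Faster algorithms for the geometric transportation problem. In \emph{SoCG}, 2017.

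\bibitem[Ahuja et~al.(1993)]{ahuja1993}
R.~K. Ahuja, T.~L. Magnanti, and J.~B. Orlin. \emph{Network Flows: Theory, Algorithms, and Applications}. Prentice Hall, 1993.

\bibitem[Arora(1998)]{arora1998}
S.~Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. \emph{Journal of the ACM}, 45, 1998.

\bibitem[Atkinson and Vaidya(1995)]{atkinson1995}
D.~S. Atkinson and P.~M. Vaidya. Using geometry to solve the transportation problem in the plane. \emph{Algorithmica}, 13, 1995.

\bibitem[de~Berg et~al.(2008)]{deberg2008}
M.~de~Berg, O.~Cheong, M.~van Kreveld, and M.~Overmars. \emph{Computational Geometry: Algorithms and Applications}. Springer, third edition, 2008.

\bibitem[Bernstein et~al.(2022)]{bernstein2022}
A.~Bernstein, D.~Nanongkai, and C.~Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. In \emph{FOCS}, 2022.

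\bibitem[Cabello et~al.(2024)]{cabello2024}
S.~Cabello, S.-W. Cheng, O.~Cheong, and C.~Knauer. Geometric matching and bottleneck problems. In \emph{SoCG}, 2024.

\bibitem[Callahan and Kosaraju(1995)]{callahan1995}
P.~B. Callahan and S.~R. Kosaraju. A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields. \emph{Journal of the ACM}, 42, 1995.

\bibitem[Chen et~al.(2022)]{chen2022}
L.~Chen, R.~Kyng, Y.~P. Liu, R.~Peng, M.~Probst~Gutenberg, and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. In \emph{FOCS}, 2022.

\bibitem[Feder and Motwani(1995)]{feder1995}
T.~Feder and R.~Motwani. Clique partitions, graph compression and speeding-up algorithms. \emph{Journal of Computer and System Sciences}, 51, 1995.

\bibitem[Fox and Lu(2020)]{fox2020}
K.~Fox and J.~Lu. A near-linear time approximation scheme for geometric transportation with arbitrary supplies and spread. In \emph{SoCG}, 2020.

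\bibitem[Gabow and Tarjan(1989)]{gabow1989}
H.~N. Gabow and R.~E. Tarjan. Faster scaling algorithms for network problems. \emph{SIAM Journal on Computing}, 18, 1989.

\bibitem[Gattani et~al.(2023)]{gattani2023}
A.~G. Gattani, S.~Raghvendra, and P.~Shirzadian. A robust exact algorithm for the Euclidean bipartite matching problem. In \emph{NeurIPS}, 2023.

\bibitem[Gottlieb et~al.(2017)]{gottlieb2017}
L.-A. Gottlieb, A.~Kontorovich, and R.~Krauthgamer. Efficient regression in metric spaces via approximate Lipschitz extension. \emph{IEEE Transactions on Information Theory}, 63, 2017.

\bibitem[Hochbaum and Shanthikumar(1990)]{hochbaum1990}
D.~S. Hochbaum and J.~G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. \emph{Journal of the ACM}, 37, 1990.

\bibitem[Kaplan et~al.(2020)]{kaplan2020}
H.~Kaplan, W.~Mulzer, L.~Roditty, P.~Seiferth, and M.~Sharir. Dynamic planar Voronoi diagrams for general distance functions and their algorithmic applications. \emph{Discrete \& Computational Geometry}, 64, 2020.

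\bibitem[Khesin et~al.(2019)]{khesin2019}
A.~B. Khesin, A.~Nikolov, and D.~Paramonov. Preconditioning for the geometric transportation problem. In \emph{SoCG}, 2019.

\bibitem[Klein and Subramanian(1997)]{klein1997}
P.~N. Klein and S.~Subramanian. A randomized parallel algorithm for single-source shortest paths. \emph{Journal of Algorithms}, 25, 1997.

\bibitem[von Luxburg and Bousquet(2004)]{luxburg2004}
U.~von Luxburg and O.~Bousquet. Distance-based classification with Lipschitz functions. \emph{Journal of Machine Learning Research}, 5, 2004.

\bibitem[Matou\v{s}ek(1992)]{matousek1992}
J.~Matou\v{s}ek. Efficient partition trees. \emph{Discrete \& Computational Geometry}, 8, 1992.

\bibitem[McShane(1934)]{mcshane1934}
E.~J. McShane. Extension of range of functions. \emph{Bulletin of the American Mathematical Society}, 40, 1934.

\bibitem[Rohatgi(2019)]{rohatgi2019}
D.~Rohatgi. Conditional hardness of earth mover distance. In \emph{APPROX/RANDOM}, 2019.

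\bibitem[Sharathkumar(2013)]{sharathkumar2013}
R.~Sharathkumar. A sub-quadratic algorithm for bipartite matching of planar points with bounded integer coordinates. In \emph{SoCG}, 2013.

\bibitem[Sharathkumar and Agarwal(2012)]{sharathkumar2012}
R.~Sharathkumar and P.~K. Agarwal. Algorithms for the transportation problem in geometric settings. In \emph{SODA}, 2012.

\bibitem[Sharir and Agarwal(1995)]{sharir1995}
M.~Sharir and P.~K. Agarwal. \emph{Davenport--Schinzel Sequences and Their Geometric Applications}. Cambridge University Press, 1995.

\bibitem[Vaidya(1989)]{vaidya1989}
P.~M. Vaidya. Geometry helps in matching. \emph{SIAM Journal on Computing}, 18, 1989.

\bibitem[Whitney(1934)]{whitney1934}
H.~Whitney. Analytic extensions of differentiable functions defined in closed sets. \emph{Transactions of the American Mathematical Society}, 36, 1934.

\end{thebibliography}

\end{document}
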